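\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}
\newtheorem{prop}[lem]{{\sc Proposition}}

\title{Hearing an analytic convex drum from the outside}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex plane domain whose exterior Riemann map is a Laurent polynomial is determined by its Dirichlet spectrum among analytic convex domains. These domains are dense, and no symmetry, genericity or closeness to a disc is assumed. The proof shows that the heat invariants of any analytic convex domain determine its scattering phase shifts, its whole Dirichlet spectrum, and the moduli of the coefficients of its exterior Riemann map.
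\end{abstract}

\maketitle

Two bounded plane domains are \emph{isospectral} if their Dirichlet Laplacians have the same eigenvalues $\lambda_1<\lambda_2\le\cdots$. A domain is \emph{spectrally determined} in a class if it is congruent to every member of the class that is isospectral to it. A deformation is \emph{trivial} if all its members are congruent. The most accessible spectral invariants of a smooth domain are its \emph{heat invariants}, the coefficients of the expansion of $\sum_j e^{-t\lambda_j}$ in powers of $\sqrt t$ as $t\downarrow0$.

Let $\acal$ be the class of bounded convex domains in $\C$ with real analytic boundary. The curvature is allowed to vanish. The \emph{exterior Riemann map} of $\Omega\in\acal$ is the conformal map
\begin{equation}\label{psi}
\psi(w)=cw+a_0+\sum_{n\ge1}a_nw^{-n},\qquad c>0,
\end{equation}
from $\{|w|>1\}$ onto $X=\C\setminus\overline\Omega$. The number $c$ is the logarithmic capacity, and $a_0$ only records the position of $\Omega$.

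\begin{maintheo}\label{DET}
Let $\Omega\in\acal$, and suppose that either
\begin{enumerate}
\item[(i)] only finitely many $a_n$ are non-zero, or
\item[(ii)] $a_n\ge0$ for every $n\ge1$.
\end{enumerate}
If $\tilde\Omega\in\acal$ has the same heat invariants as $\Omega$, in particular if it is isospectral to $\Omega$, then $\tilde\Omega$ is congruent to $\Omega$.
\end{maintheo}

Every finite sequence of complex numbers with $\sum n^2|a_n|<c$ defines a domain of type (i). The ellipses, of any eccentricity, are the case $a_n=0$ for $n\ge2$. Truncating \eqref{psi} shows that type (i) is $C^\infty$ dense among smooth convex domains of positive curvature.

Zhou \cite[Theorem 1]{Zh} has proved that if two $C^\infty$ convex domains of positive curvature are isospectral and one is analytic, then so is the other. This removes the analyticity assumption on $\tilde\Omega$.

\begin{maincor}\label{SMOOTH}
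Let $\Omega$ be as in Theorem \ref{DET}, with positive curvature. Then $\Omega$ is spectrally determined among $C^\infty$ convex domains of positive curvature. Every isospectral deformation of $\Omega$ through $C^\infty$ domains that is continuous in the $C^2$ topology is trivial.
\end{maincor}

Non-congruent isospectral polygons exist \cite{GWW}, but Kac's question \cite{Ka} is open for smooth domains and for convex plane domains. Hezari and Zelditch \cite{HZ} proved that ellipses are infinitesimally rigid under deformations that keep both of their symmetries. They later proved that ellipses of small eccentricity are determined among all smooth domains \cite{HZ2}, and Koval \cite{Ko} proved local uniqueness for almost every ellipse. Marvizi and Melrose \cite{MM} and Watanabe \cite{W} found spectrally determined domains by solving extremal problems. The results on analytic domains in \cite{Z,HZ3} apply to infinite dimensional classes, but require a symmetry and non-degeneracy conditions of both domains. To our knowledge, Theorem \ref{DET} gives the first explicit dense family of drums that can be heard.

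Most of these results come from periodic billiard orbits. Our proof uses no periodic orbits and no form of the Birkhoff conjecture. It rests on the following theorem, which holds for all of $\acal$.

\subsection{From the heat invariants to the exterior}

The Grunsky coefficients of $\psi$ are defined by
\begin{equation}\label{grunsky}
\log\frac{\psi(u)-\psi(w)}{c(u-w)}=-\sum_{n,k\ge1}b_{nk}u^{-n}w^{-k}.
\end{equation}
Let $B_{p,q}$ be the matrix $(\sqrt{nk}\,b_{nk})_{n\le p,\,k\le q}$, and put
$$G_{p,q}=\det(I-B_{p,q}B_{p,q}^*).$$
For example, $G_{1,q}=1-c^{-2}\sum_{k=1}^qk|a_k|^2$. Let $S(k)$ be the scattering matrix of the Dirichlet obstacle $\overline\Omega$ at wave number $k>0$. We say that two obstacles have \emph{the same phase shifts} if, for every $k>0$, their scattering matrices have the same eigenvalues other than $1$, with multiplicity.

\begin{maintheo}\label{OUT}
For $\Omega,\tilde\Omega\in\acal$ the following are equivalent:
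\begin{enumerate}
\item[(a)] they have the same heat invariants;
\item[(b)] they are isospectral;
\item[(c)] they have the same phase shifts.
\end{enumerate}
When these hold, $c=\tilde c$ and $G_{p,q}=\tilde G_{p,q}$ for all $p,q\ge1$. In particular
$$|a_n|=|\tilde a_n|\qquad\text{for every }n\ge1.$$
\end{maintheo}

The implication (c)$\Rightarrow$(b) is the inside--outside duality of Eckmann and Pillet \cite{EP}. The new implication is (a)$\Rightarrow$(c). That the divergent heat expansion should carry global spectral information was argued by Berry and Howls \cite{BH}; the equivalence of (a) and (b) shows that in $\acal$ it carries all of it.

Sarnak \cite{Sa} conjectured that smooth plane domains have no non-trivial isospectral deformations. De Simoi, Kaloshin and Wei \cite{DKW} proved this for axially symmetric domains close to a disc. For analytic convex domains no closeness is needed.

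\begin{maincor}\label{AXIS}
Let $\Omega_\eps$, $0\le\eps\le1$, be isospectral domains, each with an axis of symmetry. The deformation is trivial in each of the following cases:
\begin{enumerate}
\item all $\Omega_\eps$ lie in $\acal$, and the family is Hausdorff continuous;
\item $\Omega_0\in\acal$ has positive curvature, all $\Omega_\eps$ are $C^\infty$, and the family is $C^2$ continuous.
\end{enumerate}
\end{maincor}

\subsection{The role of the universal cover}

The interior and exterior Dirichlet problems have the same local expansions, up to signs. For an analytic boundary these expansions determine the exterior wave trace for a short time. On $X$ itself, rays creeping around the obstacle close up, and this obstructs analytic continuation in time. On the universal cover of $X$ no ray closes up. We show in \S\ref{COVER} that the trace on the cover is analytic for all positive times, and so is determined by the heat invariants. Following \cite{HZ}, we write the trace as a boundary integral by means of Hadamard's variation, here under dilations. The analyticity comes from complex scaling \cite{SZ} along a vector field of Morawetz type \cite{MRS}.

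In \S\ref{FLUX} we examine the same trace at low frequency, where it is governed by conformal geometry. It is an average over Aharonov--Bohm fluxes, and the main task is to undo the average. For the appearance of the capacity in low frequency scattering see \cite{CD}, and for that of Grunsky coefficients in exterior potential problems see \cite{JL}. In \S\ref{POLY} we recover $\psi$ from the numbers $G_{p,q}$.

\subsection{Limitations}

We do not prove that every domain of $\acal$ is spectrally determined. By Theorem \ref{OUT}, this would follow if the $G_{p,q}$ always determined the arguments of the $a_n$ up to rotation and reflection. We prove that only in cases (i) and (ii). Convexity of $\tilde\Omega$ is assumed rather than deduced from the spectrum; its essential use is in Lemma \ref{LONG}. Only the Dirichlet condition is treated.

\section{The Hadamard trace on the universal cover}\label{COVER}

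In \S\S\ref{COVER}--\ref{FLUX}, $\Omega$ and $\tilde\Omega$ are domains of $\acal$ with the same heat invariants. Objects attached to $\tilde\Omega$ carry a tilde. After translations and a common dilation, both domains contain $0$ and have closure in $\{|z|<1/2\}$.

Let $z(s)$ be an arclength parametrization of $\partial\Omega$, with outward normal $\nu$ and curvature $\kk\ge0$. The map $(s,y)\mapsto z(s)+y\nu(s)$ identifies the universal cover $\hat X$ of $X$ with the half plane $y>0$, with metric
\begin{equation}\label{metric}
J^2ds^2+dy^2,\qquad J=1+\kk(s)y.
\end{equation}
We write $\mathcal Q_R=(-R,R)\times(0,R)$.

\subsection{Boundary values of the resolvent}

Let $L\ge0$ be the Dirichlet Laplacian of a metric $g$ on a surface, and let $o$ be a smooth boundary point. Put
$$e_g(o,\kappa)=\partial_\nu\partial_{\nu'}(L+\kappa^2)^{-4}(o,o),$$
where the normal derivatives act on the two variables of the kernel. By elliptic regularity near $o$, the functional $f\mapsto\partial_\nu((L+\kappa^2)^{-2}f)(o)$ is bounded on $L^2$. If we write it as $\int uf\,dA$, then $e_g=\int u^2dA$.

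This description also defines $e_g$ for complex metrics on $\mathcal Q_R$ close to a real one, with $o=(0,0)$, $dA=\sqrt{\det g}\,ds\,dy$ and $\partial_\nu=\sqrt{g^{yy}}\,\partial_y$. It shows that $e_g$ depends holomorphically on $\kappa$ and on holomorphic parameters in $g$. It also shows that
\begin{equation}\label{bounded}
|e_g(o,\kappa)|\le C\quad\text{if }\ |\kappa|\ge1\ \text{ and }\ \|(L+\kappa^2)^{-1}\|\le C_0|\kappa|^{-2},
\end{equation}
because $L(L+\kappa^2)^{-1}$ is then bounded. Here $C$ depends only on $C_0$, on bounds for the density of $dA$, and on bounds for $g$ near $o$.

For a real metric, $e_g$ is the integral of $(\lambda^2+\kappa^2)^{-4}$ against a positive measure in $\lambda$. So it is holomorphic for $\Re\kappa>0$, and
\begin{equation}\label{poly}
|e_g(o,\kappa)|\le C|\kappa|^8\qquad(\Re\kappa\ge1).
\end{equation}
If two real surfaces are isometric within distance $T\ge4$ of $o$, then
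\begin{equation}\label{local}
|e_{g_1}(o,\kappa)-e_{g_2}(o,\kappa)|\le Ce^{-T\kappa/2}\qquad(\kappa\ge1),
\end{equation}
with $C$ depending only on the geometry near $o$. Indeed, $(\lambda^2+\kappa^2)^{-4}$ is the cosine transform of $\kappa^{-7}P(\kappa|\tau|)e^{-\kappa|\tau|}$ for a fixed cubic $P$. Split this function with a cutoff equal to $1$ for $|\tau|\le T-1$ and supported in $|\tau|<T$. By finite propagation speed the first piece contributes equally on both surfaces. The transform of the second is $O(e^{-T\kappa/2}(1+\lambda^2)^{-4})$.

Define the interior and exterior traces
$$\mathcal I(\kappa)=\int_{\partial\Omega}(z\cdot\nu)\,e_\Omega(z,\kappa)\,ds,\qquad
E(\kappa)=\int_{\partial\Omega}(z\cdot\nu)\,e_{\hat X}(z,\kappa)\,ds.$$
In the second integral any lift of $z$ may be used. Hadamard's formula for a dilation is Rellich's identity $\int(z\cdot\nu)|\partial_\nu u_j|^2ds=2\lambda_j$ for normalized eigenfunctions. Hence
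$$\mathcal I(\kappa)=2\sum_j(\lambda_j+\kappa^2)^{-3}-2\kappa^2\sum_j(\lambda_j+\kappa^2)^{-4}.$$
Each sum is the Laplace transform of a power of $t$ times the heat trace. Our hypothesis therefore gives
\begin{equation}\label{hyp}
\mathcal I(\kappa)-\tilde{\mathcal I}(\kappa)=O(\kappa^{-\infty})\qquad(\kappa\to+\infty).
\end{equation}

\begin{prop}\label{EQUAL}
$E(\kappa)=\tilde E(\kappa)$ for all $\kappa>0$.
\end{prop}

\subsection{Short times}

\begin{lem}\label{SHORT}
There is $\tau_0>0$ such that $E(\kappa)-\tilde E(\kappa)=O(e^{-\tau_0\kappa})$ as $\kappa\to+\infty$.
\end{lem}

\begin{proof}
For an integer $R\ge8$ and a boundary point $z(s_0)$, consider on $\mathcal Q_R$ the metric
$$g_\eps=\bigl(1+\eps y\,\kk(s_0+\eps s)\bigr)^2ds^2+dy^2.$$
Since $\kk$ is analytic, there is $\delta>0$, independent of $R$ and $s_0$, such that $g_\eps$ is holomorphic in $|\eps|\le\delta/R$ and uniformly close to the Euclidean metric, with uniformly bounded derivatives. For $\eps>0$ it is the metric of a piece of $\hat X$ dilated by $1/\eps$. For $\eps<0$ it is the metric of a piece of $\Omega$ dilated by $1/|\eps|$. Each piece contains all points within distance $R/2$ of the base point.

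Let $H_R(\eps)$ be $\int(z\cdot\nu)\,e_{g_\eps}(o,1)\,ds_0$ minus the same integral for $\tilde\Omega$. Put
$$H(\eps)=\begin{cases}\eps^{-4}(E-\tilde E)(1/\eps),&\eps>0,\\
\eps^{-4}(\mathcal I-\tilde{\mathcal I})(1/|\eps|),&\eps<0.\end{cases}$$
By \eqref{bounded}, \eqref{local} and scaling, we have for $|\eps|\le\delta/R$
$$|H_R(\eps)|\le C,\qquad\text{and}\qquad|H_R(\eps)-H(\eps)|\le Ce^{-R/4}\ \text{ if }\eps\in\R\setminus\{0\}.$$
The two-constants theorem gives $b>0$ such that $|H_{R+1}-H_R|\le Ce^{-2bR}$ on $|\eps|\le\delta/2R$. So the Taylor coefficients $h_n(R)$ of $H_R$ have limits $h_n$. Since $e^{-br}r^n$ decreases for $r\ge n/b$, summing the Cauchy estimates gives
\begin{equation}\label{coeff}
|h_n(R)-h_n|\le Ce^{-2bR}(2R/\delta)^n\qquad(n\le bR).
\end{equation}
Also $|h_n(R)|\le C(R/\delta)^n$ for all $n$. For small real $\eps$, take $R=\lfloor\delta/4|\eps|\rfloor$. These estimates yield
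\begin{equation}\label{trunc}
H(\eps)=\sum_{n\le bR}h_n\eps^n+O(e^{-\tau_0/|\eps|})
\end{equation}
for some $\tau_0>0$.

Let $R_n=\max(8,\lceil n/b\rceil)$. By \eqref{coeff}, $|h_n|\le C(2R_n/\delta)^n$. For $n\le bR$ we have $2R_n|\eps|/\delta\le1/2$. Hence, for each fixed $n_0$, the terms of \eqref{trunc} with $n\ge n_0$ add up to $O(|\eps|^{n_0})$. Thus $\sum h_n\eps^n$ is the asymptotic expansion of $H$ on both sides of $0$. By \eqref{hyp} all $h_n$ vanish, and \eqref{trunc} for $\eps>0$ is the assertion.
\end{proof}

\subsection{Long times}

By \eqref{poly} we may define the continuous function
$$\mathcal E(\tau)=\frac1{2\pi i}\int_{\Re\kappa=1}e^{\kappa\tau}\kappa^{-10}E(\kappa)\,d\kappa.$$
It is an integrated form of the wave trace of $\hat X$.

\begin{lem}\label{LONG}
$\mathcal E$ is real analytic on $(0,\infty)$.
\end{lem}

\begin{proof}
Fix $T\ge4$ and a boundary point $o$. Shift $s$ so that $o=(0,0)$, and write $e(\kappa)=e_{\hat X}(o,\kappa)$. The constants below depend on $T$ but can be chosen independent of $o$. Let $g$ be the metric \eqref{metric}, and let
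$$V=a\,\partial_s+Ky\,\partial_y,\qquad a(s,y)=\frac1{J(s,y)}\int_0^sJ(s',y)\,ds'.$$
This field is analytic, is tangent to the boundary, and vanishes at $o$. In the orthonormal frame $(J^{-1}\partial_s,\partial_y)$, half the Lie derivative of $g$ along $V$ is
$$\Sigma=\begin{pmatrix}1+Ky\kk/J&J\partial_ya/2\\ J\partial_ya/2&K\end{pmatrix}.$$
Since $\kk\ge0$, we can choose the constant $K$ so that $\Sigma\ge\frac12$ on the closure of $\mathcal Q_{2T}$.

For complex $\zeta$ in a small disc, $g_\zeta=(\exp\zeta V)^*g$ is a holomorphic family of metrics on $\mathcal Q_{2T}$. By \eqref{bounded}, $e_{g_\zeta}(o,\kappa)$ is bounded for $\zeta$ in this disc and $\kappa\ge1$. For real $\zeta$ the flow fixes $o$ and maps $(\mathcal Q_{2T},g_\zeta)$ isometrically onto a part of $\hat X$ containing all points within distance $T$ of $o$. Then $e_{g_\zeta}(o,\kappa)-e(\kappa)=O(e^{-T\kappa/2})$ by \eqref{local}. Fix a small $\beta>0$ and put $f(\kappa)=e_{g_{-i\beta}}(o,\kappa)$. The two-constants theorem in the lower half disc gives
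\begin{equation}\label{close}
|e(\kappa)-f(\kappa)|\le Ce^{-T\kappa/4}\qquad(\kappa\ge1).
\end{equation}

In the same frame, the inverse of $g_{-i\beta}$ is $I+2i\beta\Sigma+O(\beta^2)$. So for $u\in H^1_0(\mathcal Q_{2T})$ its Laplacian $L$ satisfies
$$\langle Lu,u\rangle=p(u)+O(\|\nabla u\|\,\|u\|),$$
where $|p(u)|\ge\frac12\|\nabla u\|^2$ and $\beta/2\le\arg p(u)\le C\beta$. Suppose that
\begin{equation}\label{sector}
0\le\arg\kappa\le\pi/2+\beta/8,\qquad|\kappa|\ge\kappa_0.
\end{equation}
The angle between $p(u)$ and $\kappa^2$ is then at most $\pi-\beta/4$. If $\kappa_0$ is large, it follows that
$$|\langle(L+\kappa^2)u,u\rangle|\ge C^{-1}\bigl(\|\nabla u\|^2+|\kappa|^2\|u\|^2\bigr).$$
By the Lax--Milgram lemma and \eqref{bounded}, $f$ is holomorphic and bounded in the region \eqref{sector}.

The function $\kappa^{-8}e^{T\kappa/4}(e(\kappa)-f(\kappa))$ has exponential type in the quadrant $\Re\kappa\ge\kappa_0$, $\Im\kappa\ge0$. It is bounded on both edges by \eqref{poly} and \eqref{close}. By the Phragm\'en--Lindel\"of principle it is bounded in the quadrant.

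The contribution of $o$ to $\mathcal E(\tau)$ is $(z\cdot\nu)/\pi$ times the imaginary part of $\int_{\kappa_0}^{\kappa_0+i\infty}e^{\kappa\tau}\kappa^{-10}e(\kappa)\,d\kappa$. For $0<\tau<T/4$ this integral equals
$$\int_\Gamma e^{\kappa\tau}\kappa^{-10}f(\kappa)\,d\kappa+\int_{\kappa_0}^\infty e^{\kappa\tau}\kappa^{-10}\bigl(e(\kappa)-f(\kappa)\bigr)\,d\kappa,$$
where $\Gamma$ follows the circle $|\kappa|=\kappa_0$ and then the ray $\arg\kappa=\pi/2+\beta/8$. The first term is holomorphic for $|\arg\tau|<\beta/8$, and the second for $\Re\tau<T/4$. Integrating over $o$ shows that $\mathcal E$ is analytic on $(0,T/4)$, and $T$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{EQUAL}]
By Lemma \ref{SHORT}, \eqref{poly} and the Phragm\'en--Lindel\"of principle in two quadrants, $\kappa^{-8}e^{\tau_0\kappa}(E-\tilde E)$ is bounded for $\Re\kappa\ge1$. Moving the contour to the right shows that $\mathcal E=\tilde{\mathcal E}$ for $\tau<\tau_0$. By Lemma \ref{LONG} this holds for all $\tau$. Hence $E=\tilde E$ on $\Re\kappa=1$, and so for $\Re\kappa>0$.
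\end{proof}

\section{Proof of Theorem \ref{OUT}}\label{FLUX}

We now let $\kappa$ tend to $0$. Throughout this section $t=\kappa^2/4$ and $z=re^{i\theta}$, and $w=\psi^{-1}(z)$.

\subsection{Decomposition by flux}

A function on $\hat X$ has \emph{flux} $\alpha$ if it is $e^{i\alpha\theta}$ times a function on $X$. On the circle $r=1$ we use the basis $\mathbf e_n=e^{i(\alpha+n)\theta}$, $n\in\Z$. Let $Y=X\cap\{r<1\}$. For $h$ on the circle, let $Ph$ be the solution with flux $\alpha$ of
\begin{equation}\label{bvp}
\Delta u=4tu\ \text{ in }Y,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
that equals $h$ on $r=1$. Put $N(\alpha,t)h=\partial_r(Ph)|_{r=1}$.

The problem is uniquely solvable for real $\alpha$ and $t\ge0$. Replacing $\alpha$ by $\alpha+1$ only relabels the basis. Hence $N$ is holomorphic for $\alpha$ in a strip about $\R$ and $|t|$ small. It differs by a smoothing operator from the corresponding operator for a disc centred at $0$, which is diagonal with entries $|n|+O(1)$.

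For real $\alpha$ and $\kappa>0$, let $\Lambda$ be the Dirichlet-to-Neumann operator of the region $r>1$. It is diagonal, with positive entries $-\kappa K'_{\alpha+n}(\kappa)/K_{\alpha+n}(\kappa)$. Put
$$\rho(\alpha,t)=\det\bigl((N+\Lambda)(\tilde N+\Lambda)^{-1}\bigr)>0.$$

\begin{lem}\label{AVERAGE}
For small $t>0$, the integral $\int_0^{1/2}\log\rho(\alpha,t)\,d\alpha$ is the sum of a constant multiple of $\log t$ and a function holomorphic at $t=0$.
\end{lem}

\begin{proof}
Write $\mu=\kappa^2$ and $A=N+\Lambda$. The resolvent kernel with flux $\alpha$ is the sum of the deck translates of the kernel on $\hat X$, weighted by the powers of $e^{2\pi i\alpha}$. So $E$ is the average over $\alpha\in[0,1]$ of the corresponding traces with flux $\alpha$.

On $Y\times Y$, the resolvent with flux $\alpha$ is the Dirichlet resolvent of $Y$ plus $PA^{-1}P^*$. The former is holomorphic at $\mu=0$. Since $(L+\mu)^{-4}=-\frac16\partial_\mu^3(L+\mu)^{-1}$, we have, modulo functions holomorphic at $\mu=0$,
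\begin{equation}\label{Emod}
E\equiv-\frac16\,\partial_\mu^3\int_0^1\Tr(A^{-1}Z)\,d\alpha.
\end{equation}
Here $Z$ is the smoothing operator with $\langle Zh,h\rangle=\int_{\partial\Omega}(z\cdot\nu)|\partial_\nu Ph|^2ds$.

A solution of $\Delta u=\mu u$ satisfies Rellich's identity
$$\operatorname{div}\Bigl(2\Re\bigl((z\cdot\nabla u)\nabla\bar u\bigr)-(|\nabla u|^2+\mu|u|^2)\,z\Bigr)=-2\mu|u|^2.$$
Integrate it over $Y$, using $P^*P=\partial_\mu N$, and likewise over $r>1$. This gives
$$Z=N^2+\partial_\theta^2-\mu+2\mu\,\partial_\mu N,\qquad 0=\Lambda^2+\partial_\theta^2-\mu-2\mu\,\partial_\mu\Lambda.$$
Subtracting, we find
$$A^{-1}Z=N-\Lambda-A^{-1}[\Lambda,A]+2\mu A^{-1}\partial_\mu A.$$
Write $A=A_0+A_1$, with $A_0$ diagonal and invertible and $A_1$ smoothing. The commutator term is smoothing. Its trace is zero, as one sees by differentiating the constant $\det(I+e^{is\Lambda}A_0^{-1}A_1e^{-is\Lambda})$ at $s=0$. Therefore
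$$\Tr(A^{-1}Z)-\Tr(\tilde A^{-1}\tilde Z)=\Tr(N-\tilde N)+2\mu\,\partial_\mu\log\rho.$$
The first term on the right is holomorphic at $\mu=0$. By \eqref{Emod} and Proposition \ref{EQUAL}, so is $\mu\,\partial_\mu\int_0^1\log\rho\,d\alpha$. Finally, complex conjugation shows that $\rho(1-\alpha,t)=\rho(\alpha,t)$.
\end{proof}

\subsection{A determinant with a variable condition at infinity}

The function $\rho$ involves both $t$ and $t^\alpha$. We now make these into independent variables. Let
$$j_\sigma(r)=\sum_{l\ge0}\frac{t^lr^{2l+\sigma}}{l!\,\Gamma(l+\sigma+1)}=t^{-\sigma/2}I_\sigma(\kappa r).$$
Put $\sigma_n=\alpha+n$ for $n\ge0$ and $\sigma_n=-(\alpha+n)$ for $n<0$. Define
$$U_n=\frac{j_{-\sigma_n}-t^{|n|}j_{\sigma_n}}{\sin\pi\alpha},\qquad V_n=j_{\sigma_n},\qquad
W_n=\begin{cases}U_n+\xi\,t^{n}V_n,&n\ge0,\\ U_n+\eta\,t^{|n|}V_n,&n<0,\end{cases}$$
where $\xi,\eta\in\C$. The singularity of $U_n$ at $\alpha=0$ is removable, because $I_{-n}=I_n$. The main case will be
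\begin{equation}\label{xi}
\xi=\frac{1-x}{\sin\pi\alpha},\qquad\eta=\frac{1-x^{-1}}{\sin\pi\alpha},\qquad x\ne0.
\end{equation}
Then
\begin{equation}\label{Wx}
W_n\sin\pi\alpha=j_{-\sigma_n}-x^{\pm1}t^{|n|}j_{\sigma_n},
\end{equation}
with the plus sign for $n\ge0$. For $x=t^\alpha$ this is a multiple of $K_{\alpha+n}(\kappa r)$.

Put $d_0=1$, and $d_n=\Gamma(1-\sigma_n)\sin\pi\alpha$ for $n\ne0$. These factors are holomorphic and non-zero for $\alpha\notin\Z\setminus\{0\}$. For a sequence $f=(f_n)$ of radial functions, let $[f]$ be the matrix whose $n$th column is
$$d_n\bigl(f_n(1)N-f_n'(1)\bigr)\mathbf e_n.$$
A vector $(c_n)$ lies in the kernel of $[f]$ exactly when $\sum c_nd_nf_n(r)\mathbf e_n$ has the same Cauchy data on $r=1$ as a solution of \eqref{bvp}.

The series for $j_\sigma$ shows that
$$d_nU_n(1)=1+O(|n|^{-1}),\qquad d_nU_n'(1)=-|n|+O(1),$$
and that $d_nV_n(1)$ and $d_nV_n'(1)$ decay faster than exponentially. This is locally uniform for non-integer $\alpha$, and extends to $\alpha$ near $0$ by the maximum principle. So $[U]:H^1\to L^2$ is a holomorphic family of Fredholm operators of index zero, and $[V]$ is a holomorphic family of trace class operators.

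At $t=0$ we have $d_nW_n=d_nU_n=r^{-\sigma_n}$ for $n\ne0$. The function $\bar w^{-\alpha}-w^\alpha$ is harmonic, has flux $\alpha$, and vanishes on $\partial\Omega$. Its $n$th mode is a multiple of $r^{-\sigma_n}$ for $n\neq0$, and its zeroth mode is $c^\alpha r^{-\alpha}-c^{-\alpha}r^\alpha$. For $\alpha\notin\Z$ it therefore gives an element of the kernel of $[W]$ precisely when $x$ equals
\begin{equation}\label{x0}
x_0(\alpha)=c^{-2\alpha}\,\frac{\Gamma(1+\alpha)}{\Gamma(1-\alpha)}.
\end{equation}
The logarithm of the ratio of Gamma functions is concave on $[0,\frac12]$, so $x_0\ge(2c)^{-2\alpha}$ there. Recall that $c<\frac12$.

It follows that $[U]$ is invertible for $t=0$ and $0\le\alpha\le\frac12$. Indeed, an element of its kernel gives a harmonic function on $\hat X$ with flux $\alpha$ that vanishes on the boundary, and in which only the zeroth mode can grow. Separating variables in $w$ shows that it is a multiple of $\bar w^{-\alpha}-w^\alpha$, or of $\log|w|$ if $\alpha=0$. The first is excluded because $x_0\ne1$. In the second case $U_0=-\frac2\pi(\log r+\gamma)$, where $\gamma$ is Euler's constant, and this is not a multiple of $\log(r/c)$.

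Let $\ucal$ be the strip about $\R$ with the following points removed: the non-zero integers, and the points where $[U]$ is not invertible at $t=0$ for one of the two domains. By the analytic Fredholm theorem the removed set is closed and countable. So $\ucal$ is open and connected, and it contains $[0,\frac12]$. Near $\ucal\times\{0\}$ put $M(\alpha,t)=[U]^{-1}[V]$ and
\begin{equation}\label{Phi}
\Phi(\alpha,\xi,\eta,t)=\det\bigl([U]^{-1}[W]\bigr)=\sum_{\mathcal S}\det M_{\mathcal S}\prod_{\substack{n\in\mathcal S\\ n\ge0}}\xi t^n\prod_{\substack{n\in\mathcal S\\ n<0}}\eta t^{|n|}.
\end{equation}
The sum is over finite sets $\mathcal S\subset\Z$, and $M_{\mathcal S}$ is the principal submatrix. We have $\sum|\det M_{\mathcal S}|\le\exp\|M\|_{\rm tr}$. We write $\Psi(\alpha,x,t)$ for $\Phi$ after the substitution \eqref{xi}.

Clearly $\Psi(\alpha,1,t)=1$. At $t=0$, $\Psi$ is affine in $x$ and vanishes at $x_0$. So
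\begin{equation}\label{Psi0}
\Psi(\alpha,x,0)=\frac{x_0-x}{x_0-1}=1+m\xi,\qquad m(\alpha)=\frac{\sin\pi\alpha}{x_0-1}.
\end{equation}
The function $m$ is continuous and positive on $[0,\frac12]$.

For $x=t^\alpha$, the matrix $[W]$ is $N+\Lambda$ times a diagonal matrix that does not depend on the domain. Hence $\rho$ equals $(\Psi/\tilde\Psi)(\alpha,t^\alpha,t)$ times the relative determinant of the two operators $[U]$. This last factor is holomorphic and non-zero near $[0,\frac12]\times\{0\}$. Lemma \ref{AVERAGE} becomes
\begin{equation}\label{avg}
\int_0^{1/2}\log\frac{\Psi(\alpha,t^\alpha,t)}{\tilde\Psi(\alpha,t^\alpha,t)}\,d\alpha=C_1\log t+\mathcal H(t),
\end{equation}
for any continuous branch of the logarithm, with $\mathcal H$ holomorphic at $0$.

Periodicity in the flux reduces $\Psi$ to a function of two variables. For $\alpha\in\ucal\setminus\Z$, expand $\Psi=\sum_{l\in\Z}\Psi_l(\alpha,t)x^l$ and put $R=\Psi_1/\Psi_0$. By \eqref{Psi0}, $R$ is holomorphic near $(\ucal\setminus\Z)\times\{0\}$, and $R(\alpha,0)=-1/x_0(\alpha)$.

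\begin{lem}\label{THETA}
If $\alpha+\Z\subset\ucal$, then, as power series in $t$,
$$\frac{\Psi_l}{\Psi_0}(\alpha,t)=t^{l(l-1)/2}\times\begin{cases}\prod_{i=0}^{l-1}R(\alpha+i,t),&l\ge0,\\[2pt] \prod_{i=l}^{-1}R(\alpha+i,t)^{-1},&l<0.\end{cases}$$
\end{lem}

\begin{proof}
Replace $(\alpha,x)$ by $(\alpha+1,xt)$ and $n$ by $n-1$. The right side of \eqref{Wx} is unchanged for $n\ne0$. For $n=0$ it is multiplied by $-x^{-1}$. Taking the factors $d_n$ into account, two columns of $[W]$ change: one by a constant factor, and one by a constant times $x^{-1}$. So for small $t\neq0$,
$$\Psi(\alpha+1,xt,t)=h(\alpha,t)\,x^{-1}\Psi(\alpha,x,t)$$
with $h$ independent of $x$. Thus $t^l\Psi_l(\alpha+1,t)=h\Psi_{l+1}(\alpha,t)$. Eliminating $h$ by means of the case $l=0$ gives
$$\frac{\Psi_{l+1}}{\Psi_0}(\alpha,t)=t^lR(\alpha,t)\,\frac{\Psi_l}{\Psi_0}(\alpha+1,t).$$
The formula follows by induction in both directions.
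\end{proof}

\subsection{Removing the average}

\begin{prop}\label{KEY}
We have $c=\tilde c$. Moreover $\Phi=\tilde\Phi$ for all small $\alpha$ and $t$ and all $\xi,\eta$ with $\xi+\eta=\xi\eta\sin\pi\alpha$.
\end{prop}

\begin{proof}
\emph{Step 1: a uniform estimate.} Let $0<\alpha\le\frac12$ and $|x|\le1$, and write $t=xv$. By \eqref{xi}, $\eta t=-\xi v$. So every factor $\xi t^n$ or $\eta t^{|n|}$ in \eqref{Phi} with $n\ne0$ is $O(|\xi v|)$. Also $\Re\xi\ge0$, so $|1+m\xi|$ is comparable to $1+|\xi|$. Hence there is $\delta>0$ such that, uniformly in $\alpha$ and $x$,
\begin{equation}\label{unif}
\log\frac{\Psi(\alpha,x,xv)}{1+m\xi}=O\bigl((1+|\xi|)|v|\bigr)\qquad\text{for }(1+|\xi|)|v|\le\delta.
\end{equation}
Put $\ell=\log(1/t)$. At $x=t^\alpha=e^{-\alpha\ell}$ we have $0\le\xi\le\ell$ and $v\le\sqrt t$. So the integrand in \eqref{avg} is
$$\log\frac{1+m\xi}{1+\tilde m\xi}+O(\ell\sqrt t).$$
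This is bounded, and therefore $C_1=0$.

\emph{Step 2: the capacity.} By \eqref{Psi0} and \eqref{avg},
$$\int_0^{1/2}\log\frac{1-e^{-\alpha\ell}/x_0}{1-e^{-\alpha\ell}/\tilde x_0}\,d\alpha=\text{const}+O(\ell e^{-\ell/2}).$$
The left side tends to $0$ by dominated convergence, so the constant is $0$. If $c<\tilde c$, then by \eqref{x0} the integrand is at least a positive multiple of $\alpha e^{-\alpha\ell}$. The integral is then at least a positive multiple of $\ell^{-2}$, a contradiction. By symmetry $c=\tilde c$. Thus $x_0=\tilde x_0$, $m=\tilde m$, and $R=\tilde R$ at $t=0$.

\emph{Step 3: the first coefficient that differs.} Suppose that for some $j\ge1$
$$R-\tilde R=\eps(\alpha)t^j+O(t^{j+1})\qquad\text{on }\ucal\setminus\Z.$$
We shall show that $\eps=0$. Let $F(x,v)=\log(\Psi/\tilde\Psi)(\alpha,x,xv)$. It is uniformly bounded in the region of \eqref{unif}.

Put $\Theta=\Psi/\Psi_0$, so that $\Psi=\Theta(\alpha,x,t)/\Theta(\alpha,1,t)$. We have
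$$x^lt^{l(l-1)/2}=x^{l(l+1)/2}v^{l(l-1)/2},$$
which is divisible by $v$ unless $l=0$ or $1$. So Lemma \ref{THETA} gives the following identities of power series in $x$ and $v$, for all but countably many $\alpha$:
$$\Theta=1-x/x_0+O(v),\qquad\Theta-\tilde\Theta=(xv)^j\bigl(\eps x+O(v)\bigr).$$
It follows that $F-(xv)^j\phi(\alpha,x)$ is divisible by $x^jv^{j+1}$, where
\begin{equation}\label{phi}
\phi(\alpha,x)=\eps x_0\Bigl(\frac x{x_0-x}-\frac1{x_0-1}\Bigr)=-\frac{\eps}{\sin\pi\alpha}\cdot\frac{x_0^2m^2\xi}{1+m\xi}.
\end{equation}

Take $\xi=1$, that is $x=1-\sin\pi\alpha$. By \eqref{Phi}, $F$ is then holomorphic in $(\alpha,v)$ near $(0,0)$. Its coefficient of $v^j$ is $x^j\phi$. So \eqref{phi} shows that $\eps$ is holomorphic at $\alpha=0$, with $\eps(0)=0$.

Next we claim that at $x=t^\alpha$, $v=t^{1-\alpha}$,
\begin{equation}\label{rem}
F=t^j\bigl(\phi(\alpha,t^\alpha)+O(\ell^{j+1}\sqrt t)\bigr)
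\end{equation}
uniformly in $\alpha$. Whenever $|x|\le1$ and $|\xi|\le\ell$, Cauchy's estimate in $v$ gives
$$|F-(xv)^j\phi|\le C(\ell|v|)^{j+1}.$$
We need an additional factor $x^j$ on the right. If $\alpha\ell\le1$, then $t^\alpha\ge e^{-1}$ and there is nothing to prove. If $\alpha\ell>1$, then $|\xi|\le1/\alpha\le\ell$ on the whole disc $|x|\le1$, and the Schwarz lemma in $x$ supplies the factor. This proves \eqref{rem}.

\emph{Step 4: conclusion.} Put
$$\mathcal J(\ell)=\int_0^{1/2}\frac{\eps(\alpha)\,x_0\,e^{-\alpha\ell}}{x_0-e^{-\alpha\ell}}\,d\alpha.$$
The integrand is bounded because $\eps(0)=0$, and $\mathcal J\to0$ as $\ell\to\infty$. By \eqref{avg}, \eqref{phi} and \eqref{rem},
$$t^{-j}\mathcal H(t)=\text{const}+\mathcal J(\ell)+O(\ell^{j+1}\sqrt t).$$
The left side is therefore bounded, and so holomorphic at $0$. Hence $\mathcal J$ decays exponentially in $\ell$. But if $\eps=\eps_p\alpha^p+\cdots$ with $\eps_p\ne0$, then dominated convergence and $x_0\ge1$ give
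$$\ell^{p+1}\mathcal J(\ell)\longrightarrow\eps_p\int_0^\infty\frac{y^p\,dy}{e^y-1}\ne0.$$
So $\eps$ vanishes near $0$, and hence on the connected set $\ucal\setminus\Z$.

By induction $R=\tilde R$. By Lemma \ref{THETA} and continuity, $\Psi=\tilde\Psi$. For small $\alpha\ne0$, formula \eqref{xi} parametrizes the solutions of $\xi+\eta=\xi\eta\sin\pi\alpha$. The case $\alpha=0$ follows by continuity.
\end{proof}

\subsection{Phase shifts}

Take $\alpha=0$, $\eta=-\xi$ and $\kappa=-ik$, with $k>0$ small. Letting $\alpha\to0$ in \eqref{Wx} with $x=t^\alpha$, we find
$$W_n=\pm t^{|n|/2}\Bigl(\tfrac2\pi(-1)^nK_n(\kappa r)+\bigl(\xi+\tfrac1\pi\log t\bigr)I_n(\kappa r)\Bigr).$$
Up to a factor independent of $\xi$, this is $H^{(1)}_{|n|}(kr)+2\omega J_{|n|}(kr)$, where $2i\omega=\xi+\frac1\pi\log t$. For $\omega=0$ the operator $[W]$ is invertible, by uniqueness for the outgoing exterior problem.

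Up to unitary equivalence $S(k)=I+2\mathcal T$, where
$$J_{|n|}(kr)\mathbf e_n+\sum_l\mathcal T_{ln}H^{(1)}_{|l|}(kr)\mathbf e_l$$
extends to a solution vanishing on $\partial\Omega$. So $([W]|_{\omega=0})^{-1}[W]$ is conjugate to $I-2\omega\mathcal T$ by a diagonal matrix. Such a conjugation preserves principal minors, and therefore
$$\frac{\Phi}{\Phi|_{\omega=0}}=\det\bigl(I-\omega(S(k)-I)\bigr).$$
By Proposition \ref{KEY}, the right side is the same for both domains, for all $\omega$ and small $k$. It is real analytic in $k>0$, so it is the same for every $k>0$. This proves (a)$\Rightarrow$(c).

Write the eigenvalues of $S(k)$ as $e^{-2i\vartheta_j(k)}$ with $0\le\vartheta_j<\pi$. The Main Theorem of \cite{EP} applies to every smooth bounded simply connected domain. It states that $k_0^2$ is a Dirichlet eigenvalue of multiplicity $n$ if and only if exactly $n$ of the $\vartheta_j(k)$ tend to $\pi$ as $k\uparrow k_0$. This gives (c)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is clear.

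\subsection{Grunsky determinants}

Fix $p,q\ge1$. For small $t>0$, apply Proposition \ref{KEY} with
$$\xi=t^{-p-1/2},\qquad\eta=t^{-q-1/2},\qquad\sin\pi\alpha=\xi^{-1}+\eta^{-1},$$
so that $\alpha\to0$ with $t$. In \eqref{Phi}, the set $\mathcal S=\{-q,\dots,p\}$ carries the lowest power of $t$, and every other exponent is larger by at least $\frac12$. Letting $t\to0$ shows that $\det M_{\mathcal S}(0,0)$ is the same for both domains. We now compute this minor.

For a harmonic polynomial $h$, let $h^\sharp$ be the harmonic function on $X$ that equals $h$ on $\partial\Omega$ and has the form $\text{const}\cdot(\log r+\gamma)+o(1)$ at infinity. Up to universal non-zero factors in its rows and columns, $M(0,0)$ is the matrix of $h\mapsto h^\sharp$ from the basis $z^n,1,\bar z^k$ to the basis $\bar z^{-n},\log r+\gamma,z^{-k}$. The corresponding indices are $n>0$, $0$ and $-k<0$.

The Faber polynomial $F_n$ is the polynomial part of $\psi^{-1}(z)^n$ at infinity. It satisfies \cite[\S3.1]{P}
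\begin{equation}\label{faber}
F_n(\psi(w))=w^n+n\sum_{k\ge1}b_{nk}w^{-k}.
\end{equation}
Since $w=1/\bar w$ on $\partial\Omega$,
$$1^\sharp=\frac{\log|cw|+\gamma}{\log c+\gamma},\qquad F_n^\sharp=\bar w^{-n}+n\sum_kb_{nk}w^{-k},\qquad(\overline{F_k})^\sharp=\overline{F_k^\sharp}.$$
The changes of basis from $z^n$ to $F_n$, and from $z^{-k}$ to $w^{-k}$, are triangular, with powers of $c$ on the diagonal. They are compatible with truncation to $\mathcal S$. Only $1^\sharp$ has a logarithmic term. So, up to a non-zero factor depending only on $c,p,q$, the minor equals
$$\det\begin{pmatrix}I_p&(k\bar b_{nk})_{n\le p,\,k\le q}\\(nb_{nk})_{k\le q,\,n\le p}&I_q\end{pmatrix}=G_{p,q}.$$
As $c=\tilde c$, we get $G_{p,q}=\tilde G_{p,q}$. The case $p=1$ gives $|a_n|=|\tilde a_n|$. This completes the proof of Theorem \ref{OUT}.

\section{Polynomial curves and the proof of Theorem \ref{DET}}\label{POLY}

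By Theorem \ref{OUT} we may now normalize both domains so that $c=1$ and $a_0=0$. Then
\begin{equation}\label{Pi}
\frac{\psi(u)-\psi(w)}{u-w}=\Pi\Bigl(\frac1u,\frac1w\Bigr),\qquad\Pi(U,V)=1-\sum_{n,k\ge1}a_{n+k-1}U^nV^k.
\end{equation}
As the boundary is analytic, $\psi$ is univalent in $|w|>\varrho$ for some $\varrho<1$. Grunsky's inequality \cite[\S3.1]{P} says that the matrix $(\sqrt{nk}\,b_{nk})$ of a univalent function is a contraction. Applied to $\psi(\varrho w)/\varrho$, it gives
\begin{equation}\label{contr}
\sqrt{nk}\,|b_{nk}|\le\varrho^{n+k},\qquad\|B_{p,q}\|\le\varrho^2.
\end{equation}

Rotating $\Omega$ by $\zeta$, $|\zeta|=1$, multiplies $a_n$ by $\zeta^{n+1}$. We therefore give $a_n$ the \emph{weight} $n+1$. We shall use the following criterion.
\begin{quote}
$(*)$ Suppose $|\tilde a_n|=|a_n|$ for all $n$, and every Laurent monomial of weight zero in the non-zero coefficients has the same value for both domains. Then $\tilde\Omega$ is a rotation of $\Omega$.
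\end{quote}
Indeed, the map $n+1\mapsto\tilde a_n/a_n$ then extends to a character of a subgroup of $\Z$, and hence to a character of $\Z$.

\subsection{Non-negative coefficients}

Assume (ii). By \eqref{grunsky} and \eqref{Pi}, $b_{nk}$ is a polynomial of weight $n+k$ in the $a_j$, with non-negative coefficients. A monomial of degree $l$ and weight $W$ occurs in $b_{n,W-n}$ whenever $l\le n\le W-l$. So all monomials of weight $W$ occur for $n=\lfloor W/2\rfloor$.

Since $|\tilde a_j|=a_j$, we have $|\tilde b_{nk}|\le b_{nk}$. Hence each term of the series
$$-\log G_{p,q}=\sum_{l\ge1}\frac1l\Tr(B_{p,q}B_{p,q}^*)^l$$
is at least as large for $\Omega$ as for $\tilde\Omega$. The sums agree, so the first terms agree, and $|\tilde b_{nk}|=b_{nk}$. By the case of equality in the triangle inequality, all non-zero monomials in the $\tilde a_j$ of a given weight have the same argument. Now $(*)$ proves case (ii).

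\subsection{The edge of the Grunsky matrix}

Assume (i). If $a_n=0$ for all $n\ge2$, the theorem follows from $|\tilde a_n|=|a_n|$. So let $a_d$, $d\ge2$, be the last non-zero coefficient. Then $\tilde a_d$ is the last non-zero coefficient of $\tilde\psi$.

Now $\psi$ has a pole of order $d$ at $0$. Composing with the branch of $\psi^{-1}$ that fixes $\infty$, we obtain for small $w$
\begin{equation}\label{branch}
u(w)=\psi^{-1}(\psi(w))=a_dw^{-d}e^{g(w)},
\end{equation}
where $g$ is holomorphic and $g(0)=0$. For any such germ $g$, define polynomials $Q_r$ by
$$e^{\lambda g(w)}=\sum_{r\ge0}Q_r(\lambda)w^r.$$

\begin{lem}\label{EDGE}
$|Q_r(\lambda)|=|\tilde Q_r(\lambda)|$ for all $r\ge0$ and all real $\lambda$.
\end{lem}

\begin{proof}
Near $w=0$ we have $F_p(\psi(w))=u(w)^p+O(w^d)$. Formula \eqref{faber} is now an identity between Laurent polynomials. So $b_{pk}=0$ for $k>pd$, and
\begin{equation}\label{edge}
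p\,b_{p,\,pd-r}=a_d^p\,Q_r(p)\qquad(0\le r<pd).
\end{equation}

Write
$$B_{p,q}=\begin{pmatrix}B&\mathbf y\\ \mathbf x&\sqrt{pq}\,b_{pq}\end{pmatrix},\qquad B=B_{p-1,q-1}.$$
In the Hermitian matrix $\bigl(\begin{smallmatrix}I&B_{p,q}\\ B_{p,q}^*&I\end{smallmatrix}\bigr)$, take the Schur complement of the submatrix $\bigl(\begin{smallmatrix}I&B\\ B^*&I\end{smallmatrix}\bigr)$. This is a Hermitian $2\times2$ matrix. Its diagonal entries and its determinant are $G_{p,q-1}$, $G_{p-1,q}$ and $G_{p,q}$, each divided by $G_{p-1,q-1}$. Hence the modulus of its off-diagonal entry
$$\beta_{p,q}=\sqrt{pq}\,b_{pq}+\mathbf xB^*(I-BB^*)^{-1}\mathbf y$$
is the same for both domains.

Fix $r$, put $q=pd-r$, and let $p\to\infty$. The $n$th entry of $\mathbf y$ vanishes unless $n\ge p-r/d$. By \eqref{edge}, $\|\mathbf y\|=O(p^r|a_d|^p)$. By \eqref{contr}, $\|\mathbf x\|=O(\varrho^p)$ and $(I-BB^*)^{-1}$ is bounded. Therefore
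$$\beta_{p,q}=\sqrt{q/p}\;a_d^p\,\bigl(Q_r(p)+O(p^r\varrho^p)\bigr).$$
Since $|a_d|=|\tilde a_d|$, the polynomial $|Q_r(p)|^2-|\tilde Q_r(p)|^2$ tends to $0$ as $p\to\infty$. So it vanishes identically.
\end{proof}

\subsection{Recovering the arguments}

For a germ $f$ at $0$, write $f^*(w)=\overline{f(\bar w)}$.

\begin{lem}\label{PHASE}
Let $g,\tilde g$ be holomorphic germs vanishing at $0$, such that $|Q_r(\lambda)|=|\tilde Q_r(\lambda)|$ for all $r$ and all real $\lambda$. Then $\tilde g(w)$ equals $g(\zeta w)$ or $g^*(\zeta w)$ for some $\zeta$ with $|\zeta|=1$.
\end{lem}

\begin{proof}
The hypothesis says that
\begin{equation}\label{QQ}
Q_r(\lambda)Q_r^*(\lambda)=\tilde Q_r(\lambda)\tilde Q_r^*(\lambda)\qquad(\lambda\in\C).
\end{equation}
We may assume $g\ne0$. The greatest common divisor of the exponents occurring in $g$ is that of the indices $r$ with $Q_r\ne0$, so it is the same for $\tilde g$. Replacing a power of $w$ by $w$, we may assume that it is $1$. The first $r\ge1$ with $Q_r\ne0$ is the order $k$ of $g$ at $0$, and $Q_k(\lambda)$ is $\lambda$ times the leading coefficient. After rotating the variable in each germ and making a common dilation, we may assume that $wg'(w)$ and $w\tilde g'(w)$ both begin with $w^k$.

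Define a local coordinate $y$ by $y^k=wg'(w)$, with inverse
$$w=W(y)=ye^{L(y)},\qquad L(y)=\sum_{n\ge1}c_ny^n.$$
Fix a small complex $y\ne0$. In Cauchy's formula
$$Q_r(r/y^k)=\frac1{2\pi i}\oint\Bigl(\frac{e^{g(w)/y^k}}w\Bigr)^r\frac{dw}w$$
use the contour $w=W(ys)$, $|s|=1$. The expression in parentheses is $(ys)^{-1}\exp(s^k/k+O(y))$, uniformly for $s$ near the circle. Its critical points there are exactly the $k$th roots of unity $\omega$. For small $y$ these are the only local maxima of its modulus on the circle, and they are non-degenerate. Laplace's method gives, as $r\to\infty$,
\begin{equation}\label{saddle}
Q_r(r/y^k)=\frac1{\sqrt{2\pi kr}}\sum_{\omega^k=1}\bigl(A(\omega y)+O(r^{-1})\bigr)P(\omega y)^r,
\end{equation}
where $P(y)=e^{g(W(y))/y^k}/W(y)$ and $A(y)^2=yW'(y)/W(y)$. Since $\frac d{dy}g(W(y))=y^kW'/W$, we find
\begin{equation}\label{PA}
P(y)=\frac1y\exp\Bigl(\frac1k-\sum_{n\ge1}\frac{k\,c_n}{n+k}\,y^n\Bigr),\qquad A(y)^2=1+yL'(y).
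\end{equation}

Suppose that $|P(\omega y)|=|P(y)|$ on an open set, with $\omega^k=1$. Then \eqref{PA} gives $L(\omega y)=L(y)$, so $g(\omega w)=g(w)$, and so $\omega=1$. Thus, for $y$ outside a nowhere dense set, a single term dominates in \eqref{saddle}. The same is true for $g^*$, $\tilde g$ and $\tilde g^*$.

Choose a small disc of values of $y$ on which the four dominant roots $\omega_1,\dots,\omega_4$ are constant. Put
$$L_1=L(\omega_1y),\quad L_2=L^*(\omega_2y),\quad L_3=\tilde L(\omega_3y),\quad L_4=\tilde L^*(\omega_4y).$$
With $\lambda=r/y^k$, each side of \eqref{QQ} is asymptotic to $ab^r/r$ for some non-zero $a$ and $b$. Both $a$ and $b$ must agree on the two sides. By \eqref{PA} and analytic continuation in $y$, this says that
$$L_1+L_2=L_3+L_4,\qquad(1+yL_1')(1+yL_2')=(1+yL_3')(1+yL_4').$$
So the pairs $\{L_1',L_2'\}$ and $\{L_3',L_4'\}$ have the same sum and the same product. Holomorphic germs form an integral domain, so $L_3$ equals $L_1$ or $L_2$. In the first case $\tilde W(y)=\omega^{-1}W(\omega y)$ with $\omega=\omega_1/\omega_3$, which means that $\tilde g(w)=g(\omega w)$. In the second case the same holds with $g^*$ in place of $g$ and $\omega_2$ in place of $\omega_1$.
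\end{proof}

We can now finish case (i). Reflecting a domain in the real axis replaces its germ $g$ by $g^*$. By Lemmas \ref{EDGE} and \ref{PHASE} we may therefore assume $\tilde g(w)=g(\zeta w)$. By \eqref{branch},
$$\tilde u(w)=\zeta_1u(\zeta w),\qquad|\zeta|=|\zeta_1|=1.$$
For small $U\ne0$, the equation $u(w)=1/U$ has $d$ distinct solutions near $0$. By \eqref{Pi}, their reciprocals are roots of $\Pi(U,\cdot)$. They are all of its roots, because this polynomial has degree $d$. Hence $\tilde\Pi(U,V)$ and $\Pi(\zeta_1U,V/\zeta)$ have the same roots in $V$. Both equal $1$ at $V=0$, so they coincide:
$$\tilde a_{n+k-1}=\zeta_1^n\zeta^{-k}a_{n+k-1}\qquad(n,k\ge1).$$
The cases $(n,k)=(1,d)$ and $(2,d-1)$ give $\zeta^{-1}=\zeta_1$. So $\tilde a_n=\zeta_1^{n+1}a_n$ for all $n$, and $\tilde\Omega$ is a rotation of $\Omega$. This completes the proof of Theorem \ref{DET}.

\subsection{Deformations}

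\begin{proof}[Proof of Corollary \ref{SMOOTH}]
The first statement follows from Theorem \ref{DET} and Zhou's theorem. Along a $C^2$ continuous isospectral deformation, the set of parameters at which the domain is congruent to $\Omega$ is closed. It is also open, by the first statement, because positive curvature is an open condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AXIS}]
In case (1), the coefficients $a_n$ depend continuously on $\eps$, by Carath\'eodory's convergence theorem. By Theorem \ref{OUT}, $c$ and the $|a_n|$, $n\ge1$, are constant. A domain with an axis of symmetry can be moved so that all its coefficients are real. So every Laurent monomial of weight zero is real, is continuous in $\eps$, and has constant modulus. It is therefore constant, and $(*)$ applies.

In case (2), consider the closed set of $\eps$ for which $\Omega_\eps$ is congruent to $\Omega_0$. Near any of its points the domains have positive curvature, so they lie in $\acal$ by Zhou's theorem. By case (1) the set is open, and hence it is all of $[0,1]$.
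\end{proof}

\end{document}
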